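\documentclass{article}

\usepackage[british]{babel}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand*{\R}{\mathbb{R}}
\newcommand*{\C}{\mathbb{C}}
\newcommand*{\dd}{\mathrm{d}}
\newcommand*{\E}{\mathrm{e}}
\newcommand*{\I}{\mathrm{i}}
\newcommand*{\Dirac}{\mathcal{D}}
\newcommand*{\II}{\mathrm{II}}
\newcommand*{\abs}[1]{\lvert #1\rvert}
\newcommand*{\tn}[1]{\lVert #1\rVert_1}
\newcommand*{\inner}[1]{\langle #1\rangle}
\let\Re\relax
\let\Im\relax
\DeclareMathOperator{\Re}{Re}
\DeclareMathOperator{\Im}{Im}
\DeclareMathOperator{\tr}{tr}
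\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diag}{diag}

\title{Critical Shapes for the Polarisation Tensor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
  We study the critical points, at fixed volume, of the trace of the P\'olya--Szeg\H{o} polarisation tensor of a perfect conductor in~$\R^n$. We prove that they are balls, and that the critical points of weighted traces are ellipsoids, with no assumption of minimality, convexity, or topology. This follows from a classification of the classical solutions of the vectorial Bernoulli problem that are asymptotic to a linear map, which rests on the index of a Dirac operator with a potential. We further use the method to characterise Lawlor necks among area-decreasing minimal graphs with free boundary, without prescribing their angles at infinity.
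\end{abstract}

\section{Introduction}
\label{sec:introduction}

The polarisation tensor of a conductor $K \subseteq \R^n$ was studied by Schiffer and Szeg\H{o} \cite{SS49} and by P\'olya and Szeg\H{o} \cite{PS51} as a companion of the electrostatic capacity. It is the positive definite matrix $P(K)$ which assigns to a uniform electric field the dipole moment that the field induces on~$K$. Section~\ref{subsec:polarisation} contains the definition.

P\'olya and Szeg\H{o} conjectured that balls minimise the trace of the polarisation tensor at fixed volume. Kang and Milton \cite{KM08} proved, for inclusions of finite conductivity, that balls are the only minimisers, by showing that equality in the lower Hashin--Shtrikman bound characterises ellipsoids. See Colbrook and Sadeghi \cite{CS26} for the endpoint version of that bound.

For the classical scalar functionals, much more is known: the ball is the only \emph{critical} shape. This is due to Serrin \cite{Ser71} for the torsional rigidity and to Reichel \cite{Rei97} for the capacity. Henrot and Philippin \cite{HP98} characterised ellipses by planar overdetermined problems, one of which concerns polarisation. The Euler--Lagrange equation of the trace of~$P(K)$ couples $n$ potentials through a single boundary condition. It is an instance of the \emph{vectorial Bernoulli problem} \cite{CSY18,KL18,MTV20} for a map~$u$ with values in~$\R^m$,
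\begin{equation}
  \begin{cases}
    \Delta u = 0 & \text{in } \R^n \setminus K \, , \\
    u = 0 \text{ and } \abs{Du} = 1 & \text{on } \partial K \, , \\
    u(x) - Ax \to 0 & \text{as } \abs{x} \to \infty \, ,
  \end{cases} \label{eq:bernoulli}
\end{equation}
where $A$ is a linear map. Siclari and Velichkov \cite{SV26a} met this problem in their study of singular points of free boundaries. They asked for the shape of~$K$ for minimisers, and observed that the method of moving planes does not seem to apply even when $A$ is a multiple of the identity. They later showed that minimisers give ellipsoids \cite{SV26b}. These results, like those of \cite{KM08} and \cite{CS26}, concern the least value of the energy, and leave open whether there are other critical points.

In this article, we prove that there are none. If \eqref{eq:bernoulli} has a classical solution, then $K$ is an ellipsoid and the singular values of~$A$ add up to~$1$ (Theorem~\ref{thm:bernoulli}). This holds for all $n \ge 2$ and all~$m$, and $K$ may have any topology and any number of components. In Section~\ref{sec:varying}, we deduce the analogue of Serrin's theorem for the polarisation tensor of a perfect conductor: balls are the only critical shapes of its trace or its determinant, and the critical shapes of weighted traces are ellipsoids (Theorem~\ref{thm:critical} and Corollary~\ref{cor:balls}).

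An integral identity of Hashin--Shtrikman type shows that the singular values of~$A$ add up to at most~$1$, and the difficulty is to exclude a strict inequality. We show that a strict inequality would make the mean curvature of~$\partial K$ everywhere larger than the trace norm of the differential of the map $\partial_\nu u \colon \partial K \to S^{n - 1}$. This map has degree one by a monotonicity formula. The two properties are incompatible because of an index obstruction known from scalar curvature geometry \cite{Gro19,Lot21,Bre24}. Section~\ref{sec:index} gives a direct proof of the version that we need.

There is a parallel question for minimal submanifolds. Lawlor \cite{Law89} constructed special Lagrangian necks joining two $n$-planes in~$\C^n$ whose angles add up to~$\pi$. For such planes, uniqueness was proved in increasing generality by Imagi, Joyce, and Oliveira dos Santos \cite{IJO16}, Lee \cite{Lee26}, and Li and Wang \cite{LW26}. In Section~\ref{sec:necks}, we show that the angle condition is automatic for necks obtained by reflecting an area-decreasing graph (Theorem~\ref{thm:necks}). We do not treat general necks, or inclusions of finite conductivity.

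\section{Preliminaries}
\label{sec:preliminaries}

We first fix our notation and collect the facts about harmonic functions and ellipsoids that we will use. We then define the polarisation tensor and compute its first variation.

\subsection{Bodies and the Trace Norm}
\label{subsec:notation}

Here and throughout, $n \ge 2$. A \emph{body} is the closure~$K$ of a non-empty bounded open subset of~$\R^n$ with smooth boundary such that $\Omega := \R^n \setminus K$ is connected. The set~$K$ itself need not be connected. We write $\abs{K}$ for its volume, $\nu$~for the unit normal of~$\partial K$ pointing into~$\Omega$, and $H := \dv_{\partial K} \nu$ for the mean curvature. So $H = n - 1$ for the unit ball.

Let $M$ be a linear map between Euclidean spaces, with singular values $\sigma_1 \ge \sigma_2 \ge \dots$. We write $\abs{M}^2 := \sum \sigma_j^2$, and we write $\tn{M} := \sum \sigma_j$ for the \emph{trace norm}. The map $\xi \mapsto \inner{b, \xi} a$ is denoted by $a \otimes b$.

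If $w$ is harmonic outside a compact set and tends to~$0$ at infinity, then its expansion in spherical harmonics gives
\begin{equation}
  \abs{w} + \abs{x} \abs{Dw} = \mathcal{O}(\abs{x}^{- \beta}) \, , \quad \text{where } \beta := \max \{n - 2, 1\} > \tfrac{n - 2}{2} \, . \label{eq:decay}
\end{equation}
We will apply the strong maximum principle and Hopf's Lemma to continuous subharmonic functions. The latter says that if such a function is non-constant and attains its maximum at a boundary point, then it decreases at least linearly along the inward normal.

\subsection{Ellipsoids}
\label{subsec:ellipsoids}

Here we recall the potential theory of ellipsoids. Let $K = \{ \sum x_j^2 / a_j^2 \le 1 \}$, and let $N_K$ be its Newtonian potential, so that $\Delta N_K = - 1_K$ and $\nabla N_K \to 0$ at infinity. By a classical formula, $\nabla N_K(x) = - A_K x$ on~$K$, where the \emph{depolarisation matrix}~$A_K$ is diagonal with entries
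\begin{equation}
  \frac{a_1 \dotsm a_n}{2} \int_0^\infty \frac{\dd t}{(a_j^2 + t) \prod_k (a_k^2 + t)^{1/2}} \, . \label{eq:depolarisation}
\end{equation}
For other ellipsoids, we define $A_K$ by rotating and translating. This matrix is positive definite with trace~$1$, and \eqref{eq:depolarisation} shows that it is a multiple of the identity if and only if $K$ is a ball.

For an ellipsoid~$K$ centred at~$0$, let
\begin{equation}
  u_K(x) := A_K x + \nabla N_K(x) \quad \text{for } x \in \overline{\Omega} \, . \label{eq:model}
\end{equation}
On~$\partial K$, the matrix $Du_K$ is symmetric, has trace~$1$, and vanishes on tangent vectors. So it equals $\nu \otimes \nu$, and $u_K$ solves \eqref{eq:bernoulli} with $A = A_K$.

\begin{theorem}[{\cite{Div31,DF86,FS86}}] \label{thm:obstacle}
  Let $f \in C^{1, 1}(\R^n)$ be a non-negative function with $\Delta f = 1_{\{f > 0\}}$. If $\{f = 0\}$ is compact and has non-empty interior, then it is an ellipsoid.
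\end{theorem}

\subsection{Polarisation Tensor}
\label{subsec:polarisation}

Let $K$ be a body. There are a unique point $x_K \in \R^n$ and a unique harmonic map $U \colon \overline{\Omega} \to \R^n$ such that
\begin{equation*}
  U = 0 \text{ on } \partial K \quad \text{and} \quad U(x) = x - x_K + \mathcal{O}(\abs{x}^{1 - n}) \, .
\end{equation*}
Its components are the potentials around the uncharged conductor~$K$ in the coordinate fields. In particular, $\int_{\partial K} \partial_\nu U = 0$. If $K$ is disconnected, then its components are kept at a common potential. The \emph{polarisation tensor} is the matrix
\begin{equation}
  P_{i j}(K) := \int_{\partial K} x_j \, \partial_\nu U_i \, . \label{eq:def-P}
\end{equation}
If we extend $U$ by zero, then Green's formula gives
\begin{equation*}
  P_{i j}(K) = \int_{\R^n} \inner{\nabla (U_i - x_i), \nabla (U_j - x_j)} \, .
\end{equation*}
So $P(K)$ is symmetric and positive definite. For an ellipsoid centred at~$0$, we have $U = A_K^{-1} u_K$. Hence every ellipsoid satisfies
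\begin{equation}
  \partial_\nu U = A_K^{-1} \nu \quad \text{and} \quad P(K) = \abs{K} \, A_K^{-1} \, . \label{eq:P-ellipsoid}
\end{equation}

\begin{lemma}[Hadamard's formula] \label{lem:hadamard}
  If $\partial K$ moves smoothly with normal velocity~$\varphi$, then
  \begin{equation}
    \dot{P}_{i j} = \int_{\partial K} \varphi \, \partial_\nu U_i \, \partial_\nu U_j \, .
  \end{equation}
\end{lemma}

\begin{proof}
  For functions $f$ and~$g$ that are harmonic in~$\Omega$, let $[f, g]$ be the integral of $f \, \partial_\nu g - g \, \partial_\nu f$ over~$\partial K$. By Green's formula, it can also be computed on any large sphere. We have $P_{i j} = [x_j, U_i]$, and so $\dot{P}_{i j} = [x_j, \dot{U}_i]$. The function $\dot{U}_i$ is harmonic and equals $- \varphi \, \partial_\nu U_i$ on~$\partial K$. Both $\dot{U}_i$ and $U_j - x_j$ are constant up to $\mathcal{O}(\abs{x}^{1 - n})$. Letting the radius of the sphere tend to infinity, we get $[U_j - x_j, \dot{U}_i] = 0$. Hence $\dot{P}_{i j} = [U_j, \dot{U}_i]$, which is the stated integral.
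\end{proof}

\section{Index and Mean Curvature}
\label{sec:index}

In this section, we prove that the mean curvature of a body cannot strictly dominate the differential of a map of degree one to the sphere. Results of this kind are due to Gromov \cite{Gro19} and Lott \cite{Lot21}, and the trace norm was used in this context by Brendle \cite{Bre24}; see also \cite{Bar24,CHZ24}. We claim no novelty for the inequality. The proof below needs no boundary value problem and no assumption on the parity of~$n$. It uses a potential as in Callias \cite{Cal78} and Witten \cite{Wit82} (see \cite{CZ21} for such operators in comparison geometry).

\subsection{Dirac Operator with a Potential}
\label{subsec:dirac}

Here we produce the solutions to which we will apply a vanishing argument. For $a \in \R^n$, let $c(a) := a \wedge {} - \iota_a$ and $\hat{c}(a) := a \wedge {} + \iota_a$, acting on the exterior algebra $\Lambda^\ast \R^n$. Then $c(a)$ is skew with square $- \abs{a}^2$, $\hat{c}(a)$ is symmetric with square~$\abs{a}^2$, and $c(a)$ anticommutes with $\hat{c}(b)$ for all $a$ and~$b$. For a Lipschitz map $v \colon \R^n \to \R^n$, define
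\begin{equation*}
  \Dirac_v := \sum_{i = 1}^n c(e_i) \partial_i + \hat{c}(v) \quad \text{on} \quad \mathcal{H} := \{ \psi \in H^1(\R^n, \Lambda^\ast \R^n) \colon \abs{x} \psi \in L^2 \} \, .
\end{equation*}

\begin{lemma} \label{lem:index}
  Let $v \colon \R^n \to \R^n$ be a Lipschitz map with $v(x) = x$ outside a compact set, and let $\lambda > 0$. Then there is a non-zero $\psi \in \mathcal{H}$ such that
  \begin{equation}
    \int_{\R^n} \abs{\nabla \psi}^2 + \bigl( \lambda^2 \abs{v}^2 - \lambda \tn{Dv} \bigr) \abs{\psi}^2 \le 0 \, . \label{eq:bochner}
  \end{equation}
\end{lemma}

\begin{proof}
  On $k$-forms, $\Dirac_{\lambda x}^2$ is the harmonic oscillator $- \Delta + \lambda^2 \abs{x}^2 + \lambda (2 k - n)$. So $\Dirac_{\lambda x}$ is self-adjoint with domain~$\mathcal{H}$ and has discrete spectrum, and its kernel is spanned by the $0$-form $\E^{- \lambda \abs{x}^2 / 2}$. Hence it is Fredholm of index~$1$ as a map from even forms in~$\mathcal{H}$ to odd forms in~$L^2$. The difference $\Dirac_{\lambda v} - \Dirac_{\lambda x}$ is multiplication by a bounded function, and the inclusion $\mathcal{H} \subseteq L^2$ is compact. So $\Dirac_{\lambda v}$ also has index~$1$, and $\Dirac_{\lambda v} \psi = 0$ for some $\psi \ne 0$.

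  Integration by parts gives
  \begin{equation*}
    \int \abs{\Dirac_{\lambda v} \psi}^2 = \int \abs{\nabla \psi}^2 + \lambda^2 \abs{v}^2 \abs{\psi}^2 + \lambda \sum_{i = 1}^n \inner{c(e_i) \hat{c}(\partial_i v) \psi, \psi} \, ,
  \end{equation*}
  first for compactly supported smooth forms and then, by density, on~$\mathcal{H}$. The last sum does not depend on the orthonormal basis~$(e_i)$. In a basis of singular vectors of~$Dv$, we see that its absolute value is at most $\tn{Dv} \abs{\psi}^2$.
\end{proof}

\subsection{Mean Curvature Inequality}
\label{subsec:mean-curvature}

\begin{proposition} \label{prop:mean-curvature}
  Let $K$ be a body, and let $\omega \colon \partial K \to S^{n - 1}$ be a smooth map. Suppose that $\omega$ extends to a continuous map $\overline{\Omega} \to S^{n - 1}$ with $\inner{\omega(x), x} > 0$ for all large~$\abs{x}$. Then
  \begin{equation*}
    H \le \tn{\dd \omega} \quad \text{at some point of } \partial K \, ,
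  \end{equation*}
  where $\dd \omega$ is the differential along~$\partial K$.
\end{proposition}

\begin{proof}
  Suppose that $H > \tn{\dd \omega}$ everywhere. Let $s$ be the distance from~$K$, and extend $H$, $\nu$, and $\dd \omega$ to a collar of~$\partial K$ in~$\overline{\Omega}$ so that they are constant along normal lines, with $\dd \omega(\nu) := 0$. After a homotopy that fixes its boundary values, we may assume that the extension of~$\omega$ is smooth, is constant along normal lines in a collar, and equals $x / \abs{x}$ outside a compact set. Choose a smooth function~$\rho$ on~$\overline{\Omega}$ which is positive in~$\Omega$, equals $\abs{x}$ outside a compact set, and satisfies
  \begin{equation*}
    \rho = s - \tfrac{1}{2} H s^2
  \end{equation*}
  in a collar. Let $v := \rho \, \omega$ on~$\Omega$ and $v := 0$ on~$K$. Then $v$ satisfies the hypotheses of Lemma~\ref{lem:index}.

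  In the collar, we have $\Delta s = H + \mathcal{O}(s)$, and so
  \begin{equation*}
    \dv (\rho \nabla s) = 1 + \mathcal{O}(s^2) \quad \text{and} \quad Dv = (1 - H s) \, \omega \otimes \nu + s \, \dd \omega + \mathcal{O}(s^2) \, .
  \end{equation*}
  Hence
  \begin{equation*}
    \dv (\rho \nabla s) - \tn{Dv} \ge s \, (H - \tn{\dd \omega}) + \mathcal{O}(s^2) > 0 \quad \text{for } 0 < s \le 2 \delta \, ,
  \end{equation*}
  provided that $\delta > 0$ is small. Choose a smooth function $\chi \colon [0, \infty) \to [0, 1]$ with $\chi^{-1}(1) = [0, \delta]$ and $\chi = 0$ on $[2 \delta, \infty)$. Let $Y := \chi(s) \rho \nabla s$ on~$\Omega$ and $Y := 0$ on~$K$. This is a compactly supported Lipschitz vector field with $\abs{Y} \le \abs{v}$. Define
  \begin{equation*}
    V_\lambda := \lambda^2 (\abs{v}^2 - \abs{Y}^2) + \lambda (\dv Y - \tn{Dv}) \, .
  \end{equation*}
  By continuity, there is some $\delta' > \delta$ such that the second term is positive for $0 < s \le \delta'$. For $s \ge \delta'$, the function $\abs{v}^2 - \abs{Y}^2$ has a positive lower bound, and $\dv Y - \tn{Dv}$ is bounded. So we can fix $\lambda$ so large that $V_\lambda > 0$ throughout~$\Omega$. Note that $V_\lambda = 0$ in the interior of~$K$.

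  Now let $\psi$ be given by Lemma~\ref{lem:index}. Since $\int \inner{Y, \nabla \abs{\psi}^2} = - \int \abs{\psi}^2 \dv Y$, we can rewrite \eqref{eq:bochner} as
  \begin{equation*}
    \int_{\R^n} \sum_{i = 1}^n \abs{\partial_i \psi + \lambda Y_i \psi}^2 + V_\lambda \abs{\psi}^2 \le 0 \, .
  \end{equation*}
  So $\psi = 0$ on~$\Omega$ and $\nabla \psi = 0$ almost everywhere on~$K$. As $\psi \in H^1(\R^n)$, this forces $\psi = 0$, which is a contradiction.
\end{proof}

\section{Vectorial Bernoulli Problem}
\label{sec:bernoulli}

In this section, we classify the solutions of~\eqref{eq:bernoulli}. We show in Section~\ref{subsec:zeros} that a solution has no zeros in~$\Omega$, which supplies the topological hypothesis of Proposition~\ref{prop:mean-curvature}. We prove that $\tn{A} \le 1$ in Section~\ref{subsec:identity}. The reverse inequality and the classification follow in Section~\ref{subsec:classification}.

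Throughout, $K$ is a body, $A \colon \R^n \to \R^m$ is linear, and $u \in C^\infty(\overline{\Omega}, \R^m)$ solves~\eqref{eq:bernoulli}. We extend $u$ by zero to a Lipschitz map on~$\R^n$ and write $\omega := \partial_\nu u$. So
\begin{equation}
  \abs{\omega} = 1 \quad \text{and} \quad Du = \omega \otimes \nu \quad \text{on } \partial K \, , \label{eq:rank-one}
\end{equation}
where the derivative is taken from the side of~$\Omega$.

\subsection{Absence of Zeros}
\label{subsec:zeros}

Here we use the monotonicity formula of Weiss \cite{Wei99} in its vectorial form (see \cite{MTV20}).

\begin{lemma} \label{lem:no-zeros}
  The map $u$ has no zeros in~$\Omega$.
\end{lemma}

\begin{proof}
  Suppose that $u(x_0) = 0$ for some $x_0 \in \Omega$. Let $B_r$ be the ball of radius~$r$ about~$x_0$, and define
  \begin{equation*}
    F(r) := \int_{B_r \cap \Omega} (\abs{Du}^2 + 1) \quad \text{and} \quad W(r) := r^{-n} F(r) - r^{- n - 1} \int_{\partial B_r} \abs{u}^2 \, .
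  \end{equation*}
  The symmetric tensor $T := (\abs{Du}^2 + 1) I - 2 \, Du^T Du$ is divergence-free in~$\Omega$, and $T \nu = 0$ on~$\partial K$ by~\eqref{eq:rank-one}. The Divergence Theorem for $T (x - x_0)$ gives
  \begin{equation*}
    n F(r) - 2 \int_{B_r} \abs{Du}^2 = r F'(r) - 2 r \int_{\partial B_r} \abs{\partial_r u}^2
  \end{equation*}
  for almost every~$r$. Furthermore, $\int_{B_r} \abs{Du}^2 = \int_{\partial B_r} \inner{u, \partial_r u}$. Hence the locally Lipschitz function~$W$ satisfies
  \begin{equation*}
    W'(r) = 2 r^{- n - 2} \int_{\partial B_r} \abs{r \, \partial_r u - u}^2 \, .
  \end{equation*}
  Every linear map~$L$ satisfies $\int_{B_1} \abs{L}^2 = \int_{\partial B_1} \abs{L (x - x_0)}^2$. Applying this to $Du(x_0)$ and to~$A$, we see that $W(r) \to \abs{B_1}$ both as $r \to 0$ and as $r \to \infty$. So $W$ is constant, and $u$ is homogeneous of degree one about~$x_0$. Since $u$ is differentiable at~$x_0$, it is then affine on~$\R^n$. It vanishes on~$K$, and so it vanishes identically. This contradicts~\eqref{eq:rank-one}.
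\end{proof}

\begin{lemma} \label{lem:rank}
  The map $u$ takes values in $\im A$, and $A$ is injective.
\end{lemma}

\begin{proof}
  The component of~$u$ orthogonal to $\im A$ is harmonic and vanishes on~$\partial K$ and at infinity. So it is zero. In particular, $A \ne 0$. Suppose that $\ker A \ne 0$, and let $z \in \ker A$ tend to infinity. On the closed unit ball of $(\ker A)^\perp$, the maps $\xi \mapsto u(z + \xi)$ converge uniformly to the isomorphism $A \colon (\ker A)^\perp \to \im A$. By degree theory, they have a zero once $\abs{z}$ is large. This contradicts Lemma~\ref{lem:no-zeros}.
\end{proof}

Write $A = R \, (A^T A)^{1/2}$, where $R \colon \R^n \to \R^m$ is a linear isometric embedding. Replacing $u$ by $R^T u$, we may assume for the rest of this section that
\begin{equation}
  m = n \quad \text{and} \quad A \text{ is symmetric and positive definite.} \label{eq:normalisation}
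\end{equation}
Since $u(x + s \nu) = s \, \omega(x) + \mathcal{O}(s^2)$ for $x \in \partial K$, the map $u / \abs{u}$ is a continuous extension of~$\omega$ to~$\overline{\Omega}$. We also have $\inner{u(x), x} > 0$ for large~$\abs{x}$. So Proposition~\ref{prop:mean-curvature} applies to~$\omega$.

\subsection{Integral Identity}
\label{subsec:identity}

Here we combine a Pohozaev identity with the null Lagrangian that underlies the Hashin--Shtrikman bounds.

\begin{lemma} \label{lem:identity}
  We have
  \begin{equation}
    \bigl( 1 - (\tr A)^2 \bigr) \abs{K} = \int_\Omega (\dv u - \tr A)^2 + \tfrac{1}{2} \abs{Du - Du^T}^2 \, . \label{eq:identity}
  \end{equation}
  In particular, $\tr A \le 1$.
\end{lemma}

\begin{proof}
  Let $w := u - Ax$ on~$\R^n$, and let $\mathcal{E} := \int_{\R^n} \abs{Dw}^2$. By \eqref{eq:decay}, this integral is finite, and the integrations by parts below have no contribution from infinity. The map $w$ is harmonic on both sides of~$\partial K$. On~$\partial K$, its derivative is $- A$ from the inside and $\omega \otimes \nu - A$ from the outside. So Green's formula gives
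  \begin{equation*}
    \mathcal{E} = - \int_{\partial K} \inner{w, \omega} = \int_{\partial K} \inner{Ax, \omega} \, .
  \end{equation*}
  The tensor $S := Dw^T Dw - \frac{1}{2} \abs{Dw}^2 I$ is divergence-free on both sides of~$\partial K$. The outer value of~$S \nu$ minus its inner value is
  \begin{equation*}
    \bigl( \nu - A^T \omega - \inner{\omega, A \nu} \nu \bigr) - \tfrac{1}{2} \bigl( 1 - 2 \inner{\omega, A \nu} \bigr) \nu = \tfrac{1}{2} \nu - A^T \omega \, .
  \end{equation*}
  So the Divergence Theorem for~$S x$ yields
  \begin{equation*}
    \Bigl( 1 - \frac{n}{2} \Bigr) \mathcal{E} = - \int_{\partial K} \inner{\tfrac{1}{2} \nu - A^T \omega, x} = - \frac{n}{2} \abs{K} + \mathcal{E} \, .
  \end{equation*}
  Hence $\mathcal{E} = \abs{K}$.

  The identity $\int \tr ((Dw)^2) = \int (\dv w)^2$ holds for compactly supported smooth maps. It extends to our~$w$ by cutting off and mollifying, in view of~\eqref{eq:decay}. Thus
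  \begin{equation*}
    \mathcal{E} = \int_{\R^n} (\dv w)^2 + \tfrac{1}{2} \abs{Dw - Dw^T}^2 \, .
  \end{equation*}
  The integrand equals $(\tr A)^2$ on~$K$, and \eqref{eq:identity} follows.
\end{proof}

\subsection{Classification}
\label{subsec:classification}

Here we apply the maximum principle to the trace norm of~$Du$. This function plays the part of the auxiliary function in Weinberger's proof \cite{Wei71} of Serrin's theorem.

\begin{lemma} \label{lem:trace}
  We have $\tn{Du} \le 1$ in~$\Omega$ and $\tr A = 1$.
\end{lemma}

\begin{proof}
  The function $\tn{Du}$ is continuous on~$\overline{\Omega}$. It is subharmonic in~$\Omega$, as it is a convex function of the harmonic map~$Du$. It equals~$1$ on~$\partial K$ by~\eqref{eq:rank-one}, and it tends to $\tr A \le 1$ at infinity. So $\tn{Du} \le 1$.

  We now compute its normal derivative. Since $u$ is harmonic and vanishes on~$\partial K$, we have $D^2 u(\nu, \nu) = - H \omega$ there. If $e$ is tangent to~$\partial K$, then so is $\partial_e \nu$, and hence
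  \begin{equation*}
    D^2 u(e, \nu) = \partial_e (Du \, \nu) - Du \, \partial_e \nu = \dd \omega(e) \, .
  \end{equation*}
  So for $x \in \partial K$, we get
  \begin{equation*}
    Du(x + s \nu) = (1 - H s) \, \omega \otimes \nu + s \, \dd \omega + \mathcal{O}(s^2) \, .
  \end{equation*}
  As $\abs{\omega} = 1$, the differential $\dd \omega$ maps $\nu^\perp$ to~$\omega^\perp$. So the first two terms form a block-diagonal map, and their trace norms add up. Thus
  \begin{equation}
    \tn{Du(x + s \nu)} = 1 - s \, (H - \tn{\dd \omega}) + \mathcal{O}(s^2) \, . \label{eq:normal-derivative}
  \end{equation}

  Suppose that $\tr A < 1$. Then $\tn{Du}$ is not constant, and it attains its maximum at every point of~$\partial K$. So Hopf's Lemma and \eqref{eq:normal-derivative} give $H > \tn{\dd \omega}$ on all of~$\partial K$. This contradicts Proposition~\ref{prop:mean-curvature}.
\end{proof}

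\begin{theorem} \label{thm:bernoulli}
  Let $n \ge 2$ and $m \ge 1$, let $K \subseteq \R^n$ be a body, let $A \colon \R^n \to \R^m$ be a linear map, and let $u \in C^\infty(\overline{\Omega}, \R^m)$ be a solution of~\eqref{eq:bernoulli}.

  Then $K$ is an ellipsoid centred at~$0$, and there is a linear isometric embedding $R \colon \R^n \to \R^m$ such that $A = R A_K$ and $u = R u_K$, where $u_K$ is defined in~\eqref{eq:model}. In particular, $A$ is injective and $\tn{A} = 1$.
\end{theorem}

\begin{proof}
  We may assume~\eqref{eq:normalisation}. By Lemmas \ref{lem:identity} and~\ref{lem:trace}, the matrix $Du$ is symmetric in~$\Omega$, with $\tr Du = 1$ and $\tn{Du} \le 1$. So it is positive semi-definite. Hence the Lipschitz map $u \colon \R^n \to \R^n$ is the gradient of a convex function $f \in C^{1, 1}(\R^n)$ with $\Delta f = 1_\Omega$. By Lemma~\ref{lem:no-zeros}, the set on which $f$ attains its minimum is exactly~$K$. We normalise this minimum to be~$0$. Then Theorem~\ref{thm:obstacle} shows that $K$ is an ellipsoid.

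  The vector field $u - Ax - \nabla N_K$ has zero curl and zero divergence on~$\R^n$ and tends to~$0$ at infinity. So it vanishes. If $p$ is the centre of~$K$, this gives $Ax = A_K (x - p)$ on~$K$. Hence $A = A_K$, $p = 0$, and $u = u_K$.
\end{proof}

\begin{remark}
  If $n \ge 3$ and we only assume that $u = Ax + o(\abs{x})$, then $u - Ax$ converges to some $b \in \R^m$. A translation of~$\R^n$ removes~$b$ whenever $b \in \im A$. So Theorem~\ref{thm:bernoulli} covers all classical solutions with $m = n$ whose blow-down is an invertible linear map. We make no claim about the case $b \notin \im A$, which includes the problem for the capacity in~\cite{Rei97}.
\end{remark}

\section{Varying the Conductor}
\label{sec:varying}

In this section, we determine the critical shapes for the polarisation tensor.

\begin{definition}
  A body~$K$ is \emph{critical} for a functional if the first variation of that functional vanishes for every smooth deformation of~$K$ whose normal velocity~$\varphi$ satisfies $\int_{\partial K} \varphi = 0$.
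\end{definition}

\begin{theorem} \label{thm:critical}
  Let $n \ge 2$, let $B$ be a non-zero positive semi-definite symmetric $n \times n$ matrix, and let $K \subseteq \R^n$ be a body.

  Then $K$ is critical for $\tr (B P)$ if and only if $K$ is an ellipsoid and $A_K$ is a multiple of~$B^{1/2}$. In particular, there is no critical body if $B$ is singular.
\end{theorem}

\begin{proof}
  By Lemma~\ref{lem:hadamard}, the body $K$ is critical if and only if $\abs{B^{1/2} \partial_\nu U}$ is equal to a constant~$\kappa$ on~$\partial K$. The ellipsoids in the statement have this property by~\eqref{eq:P-ellipsoid}.

  Conversely, let $K$ be critical. If $\kappa = 0$, then $B^{1/2} P(K) = 0$ by~\eqref{eq:def-P}, which is impossible since $P(K)$ is positive definite. So $\kappa > 0$. After a translation, we may assume that $x_K = 0$. Then $u := \kappa^{-1} B^{1/2} U$ solves \eqref{eq:bernoulli} with $A = \kappa^{-1} B^{1/2}$. By Theorem~\ref{thm:bernoulli}, $K$ is an ellipsoid and $A_K = (A^T A)^{1/2} = A$.
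\end{proof}

\begin{corollary} \label{cor:balls}
  Let $n \ge 2$. A body in~$\R^n$ is critical for $\tr P$ if and only if it is a ball. The same holds for $\det P$, and for $\tr P^\alpha$ with $\alpha \in \R \setminus \{0, -1\}$. A body is critical for $\tr P^{-1}$ if and only if it is an ellipsoid.
\end{corollary}

\begin{proof}
  At a given body~$K$, the first variation of each of these functionals is a non-zero multiple of $\tr (B \dot{P})$ with $B = P(K)^{\alpha - 1}$, where $\alpha = 0$ stands for the determinant. By Theorem~\ref{thm:critical} and~\eqref{eq:P-ellipsoid}, the body $K$ is therefore critical if and only if it is an ellipsoid and $A_K^{\alpha + 1}$ is a multiple of the identity. The last condition is empty if $\alpha = -1$, and otherwise it says that $K$ is a ball.
\end{proof}

\section{Relation to Lawlor Necks}
\label{sec:necks}

The proof of Theorem~\ref{thm:bernoulli} has a counterpart for the minimal surface system. The trace norm becomes a sum of angles, and the integral identity becomes a calibration argument in the sense of Harvey and Lawson \cite{HL82}.

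\subsection{Half-Necks}
\label{subsec:half-necks}

Here we define the submanifolds in question and state the two results about pairs of planes that we need. A linear map is \emph{area-decreasing} if $\sigma_1 \sigma_2 < 1$.

\begin{definition} \label{def:half-neck}
  Let $n \ge 3$, and let $K \subseteq \R^n$ be a body. A \emph{half-neck} over~$K$ is the graph $\Sigma \subseteq \R^n \times \R^m$ of a continuous map $u \colon \overline{\Omega} \to \R^m$, smooth in~$\Omega$ and zero on~$\partial K$, such that
  \begin{enumerate}
    \item[(i)] $\Sigma$ is a minimal submanifold that is smooth up to its boundary,
    \item[(ii)] the inward unit conormal~$\omega$ of~$\partial \Sigma$ is orthogonal to $\Pi := \R^n \times \{0\}$, and
    \item[(iii)] $\abs{u - Ax} + \abs{x} \abs{Du - A} = \mathcal{O}(\abs{x}^{2 - n})$ for some linear map~$A$.
  \end{enumerate}
  It is \emph{area-decreasing} if $Du$ is area-decreasing at every point of~$\Omega$. Its \emph{double} is the union of the graphs of $u$ and~$- u$, where the second is given the reversed orientation.
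\end{definition}

By (i) and~(ii), the double is a stationary integral cycle. When $m = n$, we identify $\R^n \times \R^n$ with~$\C^n$ and use coordinates $z_j = x_j + \I y_j$.

\begin{theorem}[{\cite{Nan87}}] \label{thm:nance}
  Let $q_1, \dotsc, q_n$ be imaginary quaternions of norm~$1$. Then the real part of $(\dd x_1 + q_1 \dd y_1) \wedge \dotsb \wedge (\dd x_n + q_n \dd y_n)$ has comass~$1$.
\end{theorem}

\begin{theorem}[{\cite[Theorem~1.1]{LW26}}] \label{thm:li-wang}
  Let $\theta_1, \dotsc, \theta_n > 0$ satisfy $\sum \theta_j = \frac{\pi}{2}$, and let $\Pi_\pm := \diag (\E^{\pm \I \theta_j}) \, \R^n$, with the orientations induced from~$\R^n$. Let $T$ be a stationary integral $n$-cycle in~$\C^n$ whose blow-downs converge to $[\Pi_+] - [\Pi_-]$ as currents and to $\abs{\Pi_+} + \abs{\Pi_-}$ as varifolds. Then $T$ is a translate of this pair of planes or of a Lawlor neck.
\end{theorem}

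\subsection{Sum of the Angles}
\label{subsec:angles}

Here we study the function $\vartheta(M) := \sum \arctan \sigma_j(M)$, which is the sum of the principal angles between $\Pi$ and the graph of~$M$. Maximum principles for area-decreasing minimal graphs go back to Wang \cite{Wan03}.

\begin{lemma} \label{lem:subharmonic}
  Let $u$ be a smooth map from an open subset of~$\R^n$ to~$\R^n$ whose graph is minimal and whose derivative is area-decreasing. Then $\vartheta(Du)$ is subharmonic on the graph.
\end{lemma}

\begin{proof}
  Let $M$ be an area-decreasing real $n \times n$ matrix. If $\I t$ is an eigenvalue of~$M$ with $t \in \R \setminus \{0\}$, then so is $- \I t$, and $t^2 \le \sigma_1 \sigma_2 < 1$. So $I + \I M$ has no eigenvalue in $(- \infty, 0]$. Hence $\Theta(M) := \Im \tr \log (I + \I M)$ is a smooth function of~$M$, with derivative $\dot{M} \mapsto \tr ((I + M^2)^{-1} \dot{M})$.

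  We claim that $\Theta(M) \le \vartheta(M)$. Let $N$ maximise $\Theta$ on the compact set $\mathrm{O}(n) M$. Varying $N$ in the direction $X N$ with $X$ skew shows that $N (I + N^2)^{-1}$ is symmetric. This can be rearranged as
  \begin{equation*}
    N - N^T = N (N - N^T) N^T \, .
  \end{equation*}
  The map $X \mapsto N X N^T$ has norm $\sigma_1 \sigma_2 < 1$ on skew matrices. So $N$ is symmetric, and $\Theta(N)$ is the sum of the arctangents of its eigenvalues. Thus $\Theta(M) \le \Theta(N) \le \vartheta(N) = \vartheta(M)$. Note that $\Theta(M) = \vartheta(M)$ if $M$ is symmetric and positive semi-definite.

  Now fix a point~$p$ of the graph. After an orthogonal transformation of the target, we may assume that $Du$ is symmetric and positive semi-definite at~$p$. Then $\Theta(Du)$ touches $\vartheta(Du)$ from below at~$p$. The function $\Theta(Du)$ is an argument of the value~$\zeta$ of $\dd z_1 \wedge \dotsb \wedge \dd z_n$ on the unit tangent $n$-vector. The tangent space at~$p$ is Lagrangian. So if $(e_i)$ is an orthonormal basis of it, then $(\I e_i)$ is an orthonormal basis of the normal space. Let $\II$ be the second fundamental form, and let $S_k$ be the real matrix with entries $\inner{\II(e_k, e_i), \I e_j}$. Differentiating the tangent $n$-vector gives
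  \begin{equation*}
    \partial_k \zeta = \I \, (\tr S_k) \, \zeta \quad \text{and} \quad \Delta \zeta = - \sum_{k = 1}^n \bigl( \abs{S_k}^2 + (\tr S_k)^2 - \tr (S_k^2) \bigr) \, \zeta
  \end{equation*}
  at~$p$, where the derivatives of~$\II$ drop out by the Codazzi equation and minimality. So $\Delta \log \zeta$ is real at~$p$, that is, $\Delta (\Theta(Du)) = 0$ at~$p$. A continuous function with such a lower barrier at every point is subharmonic \cite{Cal58}.
\end{proof}

\begin{lemma} \label{lem:boundary-angle}
  Let $\Sigma \subseteq \R^n \times \R^n$ be a half-neck. Along each geodesic of~$\Sigma$ that leaves $\partial \Sigma$ with velocity~$\omega$, we have
  \begin{equation*}
    \vartheta(Du) = \tfrac{\pi}{2} - s \, (H - \tn{\dd \omega}) + \mathcal{O}(s^2) \, ,
  \end{equation*}
  where $s$ is the arc length.
\end{lemma}

\begin{proof}
  Let $e_1, \dotsc, e_{n - 1}$ be an orthonormal basis of $T_x \partial K$, where $x$ is the initial point. Since $\partial \Sigma \subseteq \Pi$, and $\nu$ is normal to~$\Sigma$, we have $\sum_a \II(e_a, e_a) = - H \nu$. So $\II(\omega, \omega) = H \nu$ by minimality. The projection of the geodesic to~$\Pi$ is therefore $x + \frac{1}{2} s^2 H \nu + \mathcal{O}(s^3)$. It stays in~$\overline{\Omega}$, and so $H \ge 0$.

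  Furthermore, $\II(e_a, \omega) = \dd \omega(e_a)$, since this vector is orthogonal to $\Pi$ and to~$\omega$. So up to $\mathcal{O}(s^2)$, the tangent space along the geodesic is spanned by $\omega + s H \nu$ and the vectors $e_a + s \, \dd \omega(e_a)$. The principal angles between this space and~$\Pi$ are $\frac{\pi}{2} - \arctan (s H)$ and $\arctan (s \, \sigma_a(\dd \omega))$. The lemma follows because principal angles are Lipschitz functions on the Grassmannian.
\end{proof}

\subsection{Classification of Half-Necks}
\label{subsec:necks-classification}

We first adapt the calibration argument of Lee \cite{Lee26} to a free boundary.

\begin{lemma} \label{lem:calibrated}
  Let $\Sigma$ be a half-neck, and let $\phi$ be a constant $n$-form of comass~$1$ which vanishes on~$\Pi$ and calibrates the graph of~$A$. Then $\phi$ calibrates~$\Sigma$.
\end{lemma}

\begin{proof}
  Let $\Sigma_r$ be the part of~$\Sigma$ where $\abs{x} \le r$, let $\Gamma_r$ be its outer boundary, with outward conormal~$\eta$, and let $z$ be the position vector. On~$\partial \Sigma$, we have $\inner{z, \omega} = 0$, and $\iota_z \phi$ restricts to zero. So the first variation formula and Stokes' Theorem give
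  \begin{equation*}
    n \vol(\Sigma_r) = \int_{\Gamma_r} \inner{z, \eta} \quad \text{and} \quad n \int_{\Sigma_r} \phi = \int_{\Gamma_r} \inner{z, \eta} \, \phi(T \Sigma) + \int_{\Gamma_r} \iota_{z^\perp} \phi \, .
  \end{equation*}
  As a function on the Grassmannian, $\phi$ attains its maximum at the graph of~$A$. So on~$\Gamma_r$, we have $1 - \phi(T \Sigma) = \mathcal{O}(r^{2 - 2 n})$, and the derivative of this function at~$T \Sigma$ is $\mathcal{O}(r^{1 - n})$. Since $z^\perp = \mathcal{O}(r^{2 - n})$, the last integrand is $\mathcal{O}(r^{3 - 2 n})$. Hence
  \begin{equation*}
    \int_{\Sigma_r} \bigl( 1 - \phi(T \Sigma) \bigr) = \mathcal{O}(r^{2 - n}) \, .
  \end{equation*}
  The integrand is non-negative and $n \ge 3$, and so it vanishes.
\end{proof}

\begin{theorem} \label{thm:necks}
  Let $n \ge 3$, let $\Sigma \subseteq \R^n \times \R^m$ be an area-decreasing half-neck, and let $A$ be as in Definition~\ref{def:half-neck}.

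  Then $A$ is injective, $\vartheta(A) = \frac{\pi}{2}$, and the double of~$\Sigma$ is a Lawlor neck in $\R^n \times \im A$.
\end{theorem}

\begin{proof}
  The double has density~$2$ at infinity. Suppose that $u(x_0) = 0$ for some $x_0 \in \Omega$. Then the density at $(x_0, 0)$ is also~$2$. So by the monotonicity formula, the double equals its tangent cone at that point. This cone projects onto all of~$\Pi$, whereas the double does not. Hence $u$ has no zeros in~$\Omega$.

  The components of~$u$ are harmonic on~$\Sigma$. So the proof of Lemma~\ref{lem:rank} shows that $u$ takes values in $\im A$ and that $A$ is injective. After orthogonal changes of coordinates in both factors, we may assume that $m = n$ and $A = \diag (\tan \theta_j)$ with $0 < \theta_j < \frac{\pi}{2}$. Along the geodesics in Lemma~\ref{lem:boundary-angle}, we have $u = s \, \omega + \mathcal{O}(s^2)$. So $u / \abs{u}$ extends~$\omega$, and Proposition~\ref{prop:mean-curvature} applies to~$\omega$.

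  Suppose first that $\sum \theta_j < \frac{\pi}{2}$. The function $\vartheta(Du)$ is subharmonic by Lemma~\ref{lem:subharmonic}. It extends continuously to~$\partial \Sigma$ with value~$\frac{\pi}{2}$, and it tends to $\sum \theta_j$ at infinity. So it is non-constant and attains its maximum at every point of~$\partial \Sigma$. Hopf's Lemma and Lemma~\ref{lem:boundary-angle} give $H > \tn{\dd \omega}$ everywhere. This contradicts Proposition~\ref{prop:mean-curvature}.

  Suppose next that $\sum \theta_j > \frac{\pi}{2}$. For unit imaginary quaternions $q_1, \dotsc, q_n$, let
  \begin{equation*}
    q := \E^{\theta_1 q_1} \dotsm \E^{\theta_n q_n} \, .
  \end{equation*}
  If $q_j = \pm \I$, then $\Re q = \cos (\sum \pm \theta_j)$. If we choose the signs one at a time so that each step goes towards~$0$, then the sum ends in $(- \frac{\pi}{2}, \frac{\pi}{2})$. If each step goes towards~$\pi$, then it ends in $(\frac{\pi}{2}, \frac{3 \pi}{2})$. So $\Re q$ takes both signs on~$(S^2)^n$. The subset where $q_1 \ne \pm q_2$ is connected and dense. Hence we can choose the $q_j$ such that $\Re q = 0$ and $q_1 \ne \pm q_2$. Define
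  \begin{equation*}
    \phi := \Re \bigl( \bar{q} \, (\dd x_1 + q_1 \dd y_1) \wedge \dotsb \wedge (\dd x_n + q_n \dd y_n) \bigr) \, .
  \end{equation*}
  Rotating the $j$-th coordinate plane by~$\theta_j$ turns the $j$-th factor into $\E^{\theta_j q_j} (\dd x_j' + q_j \dd y_j')$. Moving the exponentials to the left conjugates the~$q_j$ and cancels~$\bar{q}$. So $\phi$ has comass~$1$ by Theorem~\ref{thm:nance}, and it calibrates the graph of~$A$. It vanishes on~$\Pi$ since $\Re q = 0$. By Lemma~\ref{lem:calibrated}, it calibrates~$\Sigma$.

  At a point of~$K$ where $x_j$ is maximal, the tangent space of~$\Sigma$ is spanned by~$\omega$ and the vectors $\partial / \partial x_k$ with $k \ne j$. The value of~$\phi$ on this space is $\pm \omega_j \Re (\bar{q} q_j)$. As this value is~$1$, we get $q_j = \pm q$ for every~$j$. This contradicts $q_1 \ne \pm q_2$.

  So $\sum \theta_j = \frac{\pi}{2}$, and Theorem~\ref{thm:li-wang} applies to the double. Its projection to~$\Pi$ omits the interior of~$K$. So it is not a pair of planes, and hence it is a Lawlor neck.
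\end{proof}

\begin{remark}
  Conversely, half of a Lawlor neck is an area-decreasing half-neck. It consists of the points $(\xi_j \zeta_j(t))_j$ with $\xi \in S^{n - 1}$ and $t \ge 0$, where $\dot{\zeta}_j = \I \prod_{k \ne j} \bar{\zeta}_k$ and $\zeta_j(0) > 0$. The real part of $\prod \zeta_j$ is constant, and so the arguments $\psi_j$ of the $\zeta_j$ increase and have sum less than~$\frac{\pi}{2}$. Hence each $\Re \zeta_j$ increases, and we get the graph of $u(x) = \diag (\tan \psi_j(t(x))) \, x$ over the exterior of an ellipsoid. Its derivative is symmetric, and is the sum of a positive diagonal matrix and a matrix of rank one with positive trace. So $Du$ is positive definite, and $\vartheta(Du)$ equals the constant Lagrangian phase~$\frac{\pi}{2}$. For $n \ge 3$, this implies $\sigma_1 \sigma_2 < 1$.
\end{remark}

\end{document}
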